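\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\de}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\title{\L ojasiewicz inequalities for analytic billiards:\\ well-ordering of the length spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study how the lengths of closed billiard trajectories accumulate. We prove that the length spectrum of a compact real-analytic Riemannian manifold with analytic boundary is well-ordered, with order type at most $\omega^\omega$. The dimension is arbitrary, gliding trajectories are included, and no convexity or nondegeneracy is assumed. The main step shows that a convergent sequence of closed trajectories with a diverging number of reflections is eventually strictly shorter than its limit.

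As an application, the wave trace of a bounded analytic domain is smooth on an open interval immediately to the right of every nonnegative time.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{billiard trajectory} in a compact Riemannian manifold $M$ with boundary is a unit speed geodesic that is continued by the law of reflection whenever it hits $\partial M$. Limits of billiard trajectories may also touch the boundary tangentially and glide along it. We call all such curves \emph{rays}, see Definition~\ref{def:ray}. The \emph{length spectrum} $\LL(M)\subset(0,\infty)$ is the set of the lengths of closed rays, iterates included.

If $M$ is real-analytic and has no boundary, then $\LL(M)$ is discrete, because closed geodesics of bounded length are critical points of an analytic function of finitely many variables. A boundary destroys discreteness. Closed rays of bounded length can have arbitrarily many reflections, and already in the disc the lengths of the inscribed regular polygons accumulate at the perimeter.

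In this paper we address the question of which kinds of accumulation are possible in the analytic category. The answer is that lengths only accumulate from below.

\begin{theorem}[cf.\ Theorem~\ref{thm:order}]\label{thm:A}
Let $M$ be a compact real-analytic Riemannian manifold with real-analytic boundary. Then $\LL(M)$ is a closed well-ordered subset of $\R$, of order type at most $\omega^\omega$.

Moreover, for every $T\ge0$ there are $\eps>0$ and $N\in\mathbb N$ such that every closed ray with length in $[T,T+\eps]$ has length exactly $T$ and at most $N$ reflections.
\end{theorem}

The statement is reminiscent of the theorem of J\o rgensen and Thurston on volumes of hyperbolic $3$-manifolds~\cite{Th}. It fails for $C^\infty$ boundaries, see Section~\ref{sec:examples}. We derive it from the following dichotomy.

\begin{theorem}[cf.\ Theorem~\ref{thm:dichotomy}]\label{thm:B}
Let $M$ be as above, and let $\gamma_j$ be closed rays with $N_j$ reflections and lengths $L_j\to L<\infty$. If $N_j$ is bounded, then $L_j=L$ for large $j$. If $N_j\to\infty$, then $L_j<L$ for large $j$.
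\end{theorem}

The substance of Theorem~\ref{thm:B} is in its second assertion. For a strictly convex plane domain this is elementary, since an inscribed polygon is shorter than the corresponding multiple of the perimeter. In that case much finer information is available: the difference has the asymptotic expansion of Marvizi and Melrose~\cite{MM}, with exponentially small refinements for analytic boundaries due to Mart\'in, Ram\'irez-Ros and Tamarit-Sariol~\cite{MRT}. In higher dimension the elementary comparison is lost even for convex domains, as the limit is a closed geodesic of $\partial M$ which may be a degenerate saddle point of the length. Without convexity the limit may enter and leave the boundary at tangencies of high order, and the reflections may concentrate, at several scales, where the curvature of the boundary vanishes. Closed rays made of gliding and straight parts are discussed by Hezari and Zelditch~\cite{HZ}, who exclude them for generic analytic plane domains. We know of no previous result that determines the side of accumulation for arbitrary analytic domains.

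\medskip

The length spectrum is tied to the Dirichlet eigenvalues $\lambda_i$ of a smooth bounded domain $\Omega\subset\R^n$ by the \emph{Poisson relation}: the singular support of the wave trace $\sum_i\cos(t\sqrt{\lambda_i})$ is contained in $\{0\}\cup\pm\LL(\overline\Omega)$. This is due to Andersson and Melrose~\cite{AM} for strictly convex domains, and it holds in general by~\cite{MS,PS}. Hence Theorem~\ref{thm:A} has the following immediate consequence.

\begin{cor}\label{cor:wave}
Let $\Omega\subset\R^n$ be a bounded domain with real-analytic boundary. Then the nonnegative singular times of its Dirichlet wave trace form a well-ordered set of order type at most $\omega^\omega$. In particular, for every $T\ge0$ the wave trace is smooth on some interval $(T,T+\eps)$.
\end{cor}

Let us outline the proof. Inequalities of \L ojasiewicz type~\cite{Lo} control an analytic function of a fixed number of variables, whereas the number of reflections is unbounded. We first show that a ray of bounded length splits into a bounded number of pieces, each being a geodesic of $M$, a geodesic of $\partial M$, or a \emph{run}. A run is a sequence of bounces along which the curvature of the boundary is positive and almost monotone. Replacing each run having many bounces with the boundary geodesic that joins its endpoints, we obtain a point of a fixed finite-dimensional space. The replacement increases the length by some amount $D>0$, and it produces a first variation of the same order. Thus the error is never negligible, and we need to compute it.

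It turns out that $D$ varies like a subanalytic quantity $S$, the square of the curvature times the cube of the length of the run, although $D$ is much smaller than $S$. The scaling is the one familiar from whispering gallery asymptotics~\cite{La,MM}. We then use a simultaneous version of the Bochnak--\L ojasiewicz inequality~\cite{BL} to find a direction in which the excess of length has a larger logarithmic derivative than $S$. This forces the excess of the modified curve to be at most a fixed fraction of $D$, smaller than one, so the original ray has negative excess.

Two further ingredients have classical precedents. Melrose and Sj\"ostrand~\cite{MS} proved that the reflections of a single ray do not accumulate at a tangency of finite order, see also~\cite[Section~24.3]{Ho}. Our decomposition is a counterpart of this fact which is uniform over all rays. The use of an ascending chain of ideals to obtain a linear differential equation along the orbits of an analytic vector field is a standard device, see for instance~\cite{NY}.

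\bigskip
\noindent\textbf{Organization.} Section~\ref{sec:prelim} contains definitions and basic estimates. The decomposition of rays is carried out in Section~\ref{sec:decomp}. Section~\ref{sec:loja} provides the \L ojasiewicz inequality and the first variation formula for runs. The main theorems are proved in Section~\ref{sec:main}, and two examples are given in Section~\ref{sec:examples}. Appendix~\ref{app:tools} contains two facts on subsets of the line, and Appendix~\ref{app:nets} treats rays with endpoints and networks.

\section{Preliminaries}\label{sec:prelim}

Throughout the paper $M$ is a compact domain with analytic boundary in a real-analytic Riemannian manifold $\widetilde M$ of dimension at least two. Until the end of Section~\ref{sec:decomp}, the letters $c,C$ and the symbol $O(\cdot)$ refer to positive constants depending only on $M$.

\subsection{Rays}

On a collar $\{0\le x<x_0\}$ of the boundary the metric has the form $\mathrm dx^2+g_x$, where $x$ is the distance from $\partial M$ and $g_x$ is an analytic family of metrics on $\partial M$, defined for $|x|\le x_0$. We take $x_0$ so small that $\frac14g_0\le g_x\le4g_0$. For $z=(y,\eta)\in T^*\partial M$ we set
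\[
H(x,z)=\tfrac12|\eta|^2_{g_x}.
\]
The Hamiltonian vector field of a function $\varphi$ on $T^*\partial M$ is $X_\varphi=(\partial_\eta\varphi,-\partial_y\varphi)$, and we abbreviate $X_0=X_{H(0,\cdot)}$.

\begin{defn}\label{def:ray}
A \emph{ray} is a Lipschitz curve $\gamma$ in $M$ with the following properties.
\begin{itemize}
\item Away from $\partial M$ it is a unit speed geodesic.
\item On each interval on which $\gamma=(x,y)$ lies in the collar, $y$ has a $C^1$ lift $z=(y,\eta)$ such that
\begin{equation}\label{eq:ray}
z'=X_{H(x,\cdot)}(z),\qquad (x')^2+2H(x,z)=1\quad\text{almost everywhere}.
\end{equation}
\end{itemize}
A \emph{closed ray of length $L>0$} is an $L$-periodic ray, regarded as a curve defined on $\R/L\mathbb Z$.
\end{defn}

\begin{rem}
The projections of the generalized bicharacteristics of Melrose and Sj\"ostrand are rays, because the tangential variables obey Hamilton's equations also at reflections and along gliding arcs~\cite[Section~24.3]{Ho}. Definition~\ref{def:ray} is more permissive, since it lets a ray creep along a concave part of the boundary. Well-ordering and the bound on the order type pass to subsets, so they also hold for the narrower notion of length spectrum.
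\end{rem}

The lift $z$ is determined by $\gamma$, and it satisfies $|\eta|_{g_0}\le2$. Reversing time, and changing the sign of $\eta$, turns a ray into a ray. Along a ray in the collar we define
\[
\theta=\sqrt{1-2H(x,z)},\qquad u=\partial_xH(x,z),\qquad E=\tfrac12\theta^2+ux .
\]
The function $\theta$ is continuous and equals $|x'|$ almost everywhere, while $u$ and $E$ are Lipschitz. By~\eqref{eq:ray} we have $(\theta^2/2)'=-ux'$. Hence
\begin{equation}\label{eq:motion}
x''=-u\quad\text{on }\{x>0\},\qquad E'=u'x\quad\text{almost everywhere}.
\end{equation}

A \emph{contact time} is a time at which $x=0$. A \emph{chord} is an open interval on which $x>0$ and whose endpoints are contact times. A \emph{reflection} is a contact time at which $\theta>0$. Note that $\theta$ vanishes somewhere in every chord, and almost everywhere on $\{x=0\}$. Thus reflections are isolated contact times, at which $x'$ jumps from $-\theta$ to $\theta$. Integrating by parts on each chord we find the virial identity
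\begin{equation}\label{eq:virial}
\int_a^b\theta^2\de t=\int_a^bux\de t
\end{equation}
for any two contact times $a<b$ between which the ray stays in the collar.

\begin{lemma}\label{lem:compact}
Let $\gamma_j$ be closed rays with lengths $L_j\to L\in(0,\infty)$. Then a subsequence converges locally uniformly on $\R$ to a closed ray $\gamma$ of length $L$, and $\theta_j\to\theta$ locally uniformly where $\gamma$ lies in the collar. Every reflection of $\gamma$ is a limit of reflections of $\gamma_j$.
\end{lemma}

\begin{proof}
The curves $\gamma_j$ and their lifts $z_j$ are equi-Lipschitz, so they subconverge. Only the second equation in~\eqref{eq:ray} needs an argument. For large $C$ the continuous function $x_j+Ct^2$ is convex: it has positive second derivative where $x_j>0$, and it satisfies the midpoint inequality at the zeros of $x_j\ge0$. Therefore $x_j'\to x'$ almost everywhere, and the equation passes to the limit.

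On a small interval around a reflection of $\gamma$, for large $j$ we have $\theta_j>0$, and $x_j$ has an interior minimum. This minimum is necessarily a reflection.
\end{proof}

\subsection{Curvature of the boundary along a ray}

Define analytic functions on $T^*\partial M$ by
\[
\kappa_0=\partial_xH(0,\cdot),\qquad \kappa_{k+1}=X_0\kappa_k .
\]
The function $\kappa_0$ is the second fundamental form of $\partial M$, positive for the Euclidean ball, and $\kappa_k$ is homogeneous of degree $k+2$ in $\eta$. The ring of analytic germs at a point is Noetherian. So every point has a neighborhood on which some $\kappa_m$ belongs to the ideal generated by $\kappa_0,\dots,\kappa_{m-1}$. Applying $X_0$, we see that all the subsequent functions belong to that ideal. By compactness and a partition of unity we can fix $m\ge2$ and smooth functions $b_k$ such that
\begin{equation}\label{eq:noether}
\kappa_m=\sum_{k<m}b_k\kappa_k\qquad\text{on }\{|\eta|_{g_0}\le2\}.
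\end{equation}

Along a ray we write $\kappa_k(t)=\kappa_k(z(t))$. By~\eqref{eq:ray},
\begin{equation}\label{eq:chain}
\kappa_k'=\kappa_{k+1}+O(x)\quad(k<m),\qquad u=\kappa_0+O(x),\qquad u'=\kappa_1+O(x+\theta).
\end{equation}
For a time $a$ and $r\ge0$ we set
\[
Q_a(r)=\sum_{k<m}|\kappa_k(a)|\,r^k .
\]
We also fix a small length $R_0\in(0,\min\{1,x_0\})$, depending only on $M$, which will be decreased finitely many times. In particular $2R_0$ is less than the injectivity radius of $\partial M$ and than that of $\widetilde M$ at points of $M$. The constants in the following estimates do not deteriorate when $R_0$ is decreased.

\begin{lemma}\label{lem:taylor}
Let $0$ and $t\in(0,R_0]$ be contact times of a ray. Set $Q=Q_0$ and $p(s)=\sum_{k<m}\kappa_k(0)s^k/k!$. Then on $[0,t]$
\begin{equation}\label{eq:taylor}
x\le Ct^2Q(t),\qquad \theta\le CtQ(t),\qquad |u-p|\le CtQ(t),\qquad |u'-p'|\le CQ(t).
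\end{equation}
Moreover $Q_s(t)\le CQ(t)$ for every $s\in[0,t]$, and $Q(t)\le CQ_t(t)$.
\end{lemma}

\begin{proof}
All maxima are taken over $[0,t]$. Let $B=\max_sQ_s(t)$. Since $x'$ vanishes somewhere in every chord, we have $\max\theta\le t\max|u|\le t(B+C\max x)$. Also $\max x\le t\max\theta$. For small $R_0$ this gives $\theta\le2tB$ and $x\le2t^2B$.

Let $e_k=\kappa_k-p^{(k)}$. By~\eqref{eq:noether} we have $|e_m|=|\kappa_m|\le Ct^{1-m}B$. For $k<m$ we have $e_k(0)=0$ and $e_k'=e_{k+1}+O(t^2B)$. By descending induction, $|e_k|\le Ct^{1-k}B$. Hence $B\le CQ(t)+CtB$, so $B\le CQ(t)$. Now~\eqref{eq:taylor} follows from~\eqref{eq:chain}. The last inequality is obtained by reversing time.
\end{proof}

\section{Decomposition of rays}\label{sec:decomp}

\subsection{Splitting into geodesics and runs}

We write $(\cdot)_-$ for the negative part.

\begin{defn}\label{def:run}
A \emph{run} with constant $C_0$ is a ray which, after a translation and possibly a reversal of time, is defined on $[0,R]$ with $R\le R_0$, and satisfies the following conditions. The times $0$ and $R$ are contact times, $x\not\equiv0$, $u>0$ on $(0,R]$, and
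\begin{equation}\label{eq:run}
\int_0^R\Big(\frac{u'}u\Big)_-\de t\le C_0,\qquad Q_0(t)\le C_0u(t),\qquad \Big(\frac tR\Big)^mu(R)\le C_0u(t)
\end{equation}
for all $t\in[0,R]$.
\end{defn}

\begin{prop}\label{prop:decomp}
There are constants $C_0,C$ such that every ray defined on a compact interval of length $L$ splits into at most $C(1+L)$ consecutive pieces of length at most $R_0$, each of which is a unit speed geodesic of $\widetilde M$, a unit speed geodesic of $\partial M$, or a run with constant $C_0$.
\end{prop}

\begin{proof}
Divide the domain into intervals of length at most $R_0$. In each of them, the ray is a geodesic of $\widetilde M$ before the first contact time and after the last one. So it is enough to split a ray defined on an interval $I$ of length at most $R_0$, whose endpoints are contact times, into a bounded number of pieces. A piece on which $x\equiv0$ is a unit speed geodesic of $\partial M$, by~\eqref{eq:ray}. If $Q_a\equiv0$ for some contact time $a$, then $x\equiv0$ on $I$ by Lemma~\ref{lem:taylor}. We assume that this is not the case.

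\medskip\noindent\emph{Step 1: scales at which one monomial dominates.}
Let $\Lambda>1$ be a large constant. We say that $r>0$ is \emph{pure for $a$} if one of the terms $|\kappa_k(a)|r^k$ of $Q_a(r)$ is at least $\Lambda$ times the sum of the others. If $r$ is not pure, two different nonzero terms have ratio between $(m\Lambda)^{-1}$ and $m\Lambda$. Hence
\begin{equation}\label{eq:windows}
\text{the numbers not pure for $a$ lie in at most $m^2$ intervals of the form $[r,(m\Lambda)^2r]$.}
\end{equation}

Let $0<t$ be two contact times, with $t$ pure for $0$, and let $k$ be the dominant index. With $Q=Q_0$, we have $|\kappa_k(0)|t^k\ge Q(t)/2$, and Lemma~\ref{lem:taylor} gives
\begin{equation}\label{eq:monomial}
\big|u(\sigma)-\kappa_k(0)\sigma^k/k!\big|\le C(\Lambda^{-1}+R_0)\,Q(t)\qquad\text{for }\sigma\in[0,t].
\end{equation}
Recall that $u=\kappa_0$ at contact times and that $Q_t(t)\le CQ(t)$. For large $\Lambda$ and small $R_0$ we deduce that
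\begin{equation}\label{eq:pure1}
|\kappa_0(t)|\ge c_0\,Q_t(t)
\end{equation}
for a constant $c_0\in(0,1)$.

Suppose in addition that $t$ is the right endpoint of a chord $(s,t)$ with $s>0$. Then
\[
(t-s)\,\theta(s)=\int_s^t(t-\sigma)u(\sigma)\de\sigma .
\]
By Lemma~\ref{lem:taylor} on $[0,s]$, the left hand side is at most $CstQ(t)$. If $s\le t/2$, then by~\eqref{eq:monomial} the right hand side has absolute value at least $ct^2Q(t)$. So in any case $s\ge c_1t$, where $c_1>0$ does not change when $\Lambda$ is increased and $R_0$ is decreased. We now fix $\Lambda$ so large, and take $R_0$ so small, that~\eqref{eq:monomial} yields
\begin{equation}\label{eq:pure2}
s\ge c_1t\qquad\text{and}\qquad |u|\ge cQ(t)\quad\text{on }[s,t].
\end{equation}

\medskip\noindent\emph{Step 2: choice of base points.}
For a contact time $t\in I$, let $\rho(t)$ be the largest $r\in[0,1]$ such that $c_0Q_t(r)\le|\kappa_0(t)|$, and let $J_t=[t-\rho(t),t+\rho(t)]$. By~\eqref{eq:pure1} and its time reversal, if $a\ne t$ are contact times and $|t-a|$ is pure for $a$, then $a\in J_t$.

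Consider finitely many pairwise disjoint intervals $J_t$. The distance between two of their centers is pure for neither center. By~\eqref{eq:windows} and Lemma~\ref{lem:line}(a), the number of these intervals is at most $C$. By Lemma~\ref{lem:line}(b), there are at most $C$ points such that every $J_t$ contains one of them. Replace each such point with the nearest contact times in $I$ on its two sides, when they exist, and add the endpoints of $I$. We obtain a set $\mathcal B$ of at most $C$ contact times such that
\[
\operatorname{dist}(t,\mathcal B)\le\rho(t)\qquad\text{for every contact time }t\in I .
\]

Take two consecutive points of $\mathcal B$. If their midpoint is a contact time, we cut there. Otherwise it lies in a chord, whose closure we declare to be a piece. After translating and possibly reversing time, we are left with intervals $[0,T]$, where $0$ and $T$ are contact times and $\rho(t)\ge t$ for every contact time $t\in[0,T]$. By the last inequality of Lemma~\ref{lem:taylor}, on such an interval
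\begin{equation}\label{eq:nocancel}
|u(t)|=|\kappa_0(t)|\ge cQ(t)\qquad\text{for every contact time }t>0,
\end{equation}
where again $Q=Q_0$.

\medskip\noindent\emph{Step 3: removal of exceptional chords.}
For a contact time $t>0$ we have $|u'|\le CQ(t)/t$ on $[0,t]$, by~\eqref{eq:taylor}. In view of~\eqref{eq:nocancel}, we can fix $c_2\in(0,\frac12)$ such that $|u|\ge cQ(t)$ on $[(1-c_2)t,t]$.

Call a chord $(s,t)\subset[0,T]$ \emph{exceptional} if $s=0$, or if $t$ is not pure for $0$ and $s\le(1-c_2)t$. The right endpoints $t<t'$ of two chords of the second kind satisfy $t\le(1-c_2)t'$. By~\eqref{eq:windows}, there are at most $C$ exceptional chords, and we declare their closures to be pieces. Their complement in $[0,T]$ consists of at most $C$ closed intervals whose endpoints are contact times. Let $[a,a+R]$ be one of them, with $R>0$.

Let $\sigma>0$ belong to $[a,a+R]$, and let $t$ be the first contact time with $t\ge\sigma$. Either $t=\sigma$, or $\sigma$ lies in a chord that is not exceptional. By~\eqref{eq:pure2}, \eqref{eq:nocancel} and the choice of $c_2$, we have $t\le C\sigma$ and $|u(\sigma)|\ge cQ(\sigma)$. Since $Q(t)\le CQ(\sigma)$, Lemma~\ref{lem:taylor} on $[0,t]$ shows that at the time $\sigma$
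\begin{equation}\label{eq:onrun}
cQ\le|u|\le CQ,\qquad |u-p|\le C\sigma Q,\qquad |u'-p'|\le CQ,\qquad Q_a(\sigma-a)\le CQ(\sigma).
\end{equation}
In particular $u$ has constant sign on $(a,a+R]$. If the sign is negative, there are no chords by~\eqref{eq:motion}, so $x\equiv0$.

Suppose then that $u>0$ and $x\not\equiv0$. Decreasing $R_0$, we have $u/2\le p\le2u$, and hence $(u'/u)_-\le2(p'/p)_-+C$. The polynomial $p$ has at most $m$ intervals of monotonicity. On each of them $\log p$ decreases by at most $C$ within $(a,a+R]$, because $p$ is comparable to the nondecreasing function $Q$. This proves the first condition in~\eqref{eq:run}. The second one follows from~\eqref{eq:onrun}. So does the third, since $Q(a+t)\ge(t/R)^mQ(a+R)$ for $t\in[0,R]$. Hence $[a,a+R]$ is a run.
\end{proof}

From now on all runs have the constant $C_0$ of Proposition~\ref{prop:decomp}.

\subsection{Estimates along a run}

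For a run defined on $[0,R]$ we set
\[
K=\int_0^R\theta^2\de t=\int_0^Rux\de t>0,\qquad h=\max x,\qquad U=u(R).
\]

\begin{lemma}\label{lem:run}
A run is the union of a finite number $\nu$ of closed chords, and its contact times in $(0,R]$ are reflections. Moreover
\begin{equation}\label{eq:runest}
ux\le C\frac KR,\qquad \theta\le C\frac{UR}\nu,\qquad K\le C\frac{U^2R^3}{\nu^2},\qquad \frac{h^2}{RK}+\frac hU\le C\nu^{-\frac2{m+1}} .
\end{equation}
\end{lemma}

\begin{proof}
Since $0\le ux\le E$, equation~\eqref{eq:motion} reads $E'=\chi\,(u'/u)E$ with $0\le\chi\le1$. As $E\not\equiv0$, Gronwall's lemma gives $E>0$ on $(0,R]$, so the contact times there are reflections. By the first condition in~\eqref{eq:run}, for $0<s\le R$
\[
u(s)\le CU,\qquad E(s)\le CE_*,\qquad \frac{E(s)}{u(s)}\ge c\,\frac{E_*}U,\qquad\text{where }E_*=E(R).
\]
The third condition in~\eqref{eq:run} then gives $E(s)\ge c(s/R)^mE_*$. Since $\int_0^RE=\frac32K$, we find
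\[
cRE_*\le K\le CRE_* .
\]
This implies the first estimate.

Consider a chord of length $\ell$. At its highest point $x=E/u\ge cE_*/U$, while $x\le C\ell^2U$ by~\eqref{eq:motion}. Hence $\ell\ge c\sqrt{E_*}/U$. The number $\nu$ of chords is therefore finite, and $\sqrt{E_*}\le CUR/\nu$. This gives the second and third estimates. The closed chords cover $[0,R]$ because reflections are isolated.

Finally let $(s,s+\ell)$ be the longest chord. Then
\[
cU\frac{\ell^{m+1}}{R^m}\le\int_s^{s+\ell}u\de t=\theta(s)+\theta(s+\ell)\le C\frac{UR}\nu ,
\]
so $\ell\le CR\nu^{-1/(m+1)}$. The last estimate follows from $h\le C\ell\sqrt{E_*}$ and $h\le C\ell^2U$.
\end{proof}

In particular every closed ray has finitely many reflections.

\section{\L ojasiewicz inequalities and variations}\label{sec:loja}

In the rest of the paper we work with sequences indexed by $j$, and we usually omit the index. Constants may depend on the sequence but not on $j$, and $o(\cdot)$ refers to the limit $j\to\infty$.

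\subsection{A simultaneous \L ojasiewicz inequality}

We call a set or a map \emph{definable} if it is definable in the o-minimal structure $\R_{\rm an}$, that is, globally subanalytic. We need the following standard facts~\cite{vdD,DM}.
\begin{itemize}
\item Restrictions of analytic functions to compact boxes are definable. Definable sets are closed under Boolean operations and projections.
\item A point in the closure of a definable set is the limit of a definable curve in that set (curve selection), and a definable surjection has a definable section (definable choice).
\item A definable curve on $(0,s_0)$ is $C^1$ near $0$.
\item If $\varphi:(0,s_0)\to\R$ is definable and tends to $0$ as $s\to0$, then either $\varphi\equiv0$ near $0$, or $s\varphi'(s)/\varphi(s)$ tends to a positive rational number (Puiseux expansion).
\end{itemize}

The next lemma is proved by the usual curve selection argument. Applied to a function $f$ and to the coordinate functions, it gives the Bochnak--\L ojasiewicz inequality $|f(q)|\le C|q||\nabla f(q)|$. We shall also apply it to quotients that do not extend continuously to the limit point.

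\begin{lemma}\label{lem:loja}
Let $X\subset\R^N$ be open and definable, and let $g_1,\dots,g_k:X\to\R$ be definable and of class $C^1$. Let $q_j\in X$ satisfy $g_i(q_j)\to0$ for every $i$. Then there is $C$ such that, for all large $j$, some vector $V_j\in\R^N$ satisfies
\begin{equation}\label{eq:loja}
\mathrm dg_i(q_j)V_j=\lambda_{ij}\,g_i(q_j)\quad\text{with }1\le\lambda_{ij}\le C,\qquad i=1,\dots,k.
\end{equation}
\end{lemma}

\begin{proof}
Let $Y$ be the set of pairs $(q,\eps)\in X\times(0,1)$ such that at $q$ there is no vector as in~\eqref{eq:loja} with $C=1/\eps$. The set $Y$ is definable. If the statement fails, the origin lies in the closure of the image of $Y$ under the map $(q,\eps)\mapsto(g_1(q),\dots,g_k(q),\eps)$. By curve selection and definable choice, there is a definable $C^1$ curve $(q(s),\eps(s))$ in $Y$ such that $\eps(s)\to0$ and $\varphi_i(s)=g_i(q(s))\to0$ as $s\to0$.

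For each $i$, either $\varphi_i\equiv0$ near $0$, or $s\varphi_i'/\varphi_i\to w_i\in(0,\infty)$. Choose $\mu>0$ such that $\mu w_i>1$ for all indices of the second kind. For small $s$, the vector $V=\mu s\,q'(s)$ satisfies~\eqref{eq:loja} at $q(s)$ with a constant independent of $s$. This contradicts $\eps(s)\to0$.
\end{proof}

\subsection{Length and first variation of a run}

Let $y_0\ne y_1$ be points of $\partial M$ whose distance $d$ in $\partial M$ is at most $2R_0$. Let $\zeta$ be the initial unit covector of the minimizing geodesic of $\partial M$ from $y_0$ to $y_1$. We set
\begin{equation}\label{eq:data}
A=\Big(\sum_{k<m}\kappa_k(\zeta)^2d^{2k}\Big)^{1/2},\qquad S=A^2d^3,\qquad a_k=\frac{\kappa_k(\zeta)d^k}A\quad\text{if }A>0 .
\end{equation}
We regard $d,\zeta,A,S,a_k$ as functions of $(y_0,y_1)$. They are bounded, and they are analytic where $d>0$ and $A>0$. Given tangent vectors $\delta y_0,\delta y_1$ to $\partial M$, we denote by $\delta$ the corresponding derivative. If $y_0,y_1$ are the endpoints of a run on $[0,R]$, we also write
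\[
[\eta\cdot\delta y]=\eta(R)\cdot\delta y_1-\eta(0)\cdot\delta y_0 .
\]
This expression is unchanged under time reversal.

\begin{prop}\label{prop:variation}
Consider a sequence of runs with $\nu\to\infty$, and evaluate~\eqref{eq:data} at their endpoints $y_0=y(0)$, $y_1=y(R)$. Then $d>0$ and $A>0$ for large $j$, and
\begin{equation}\label{eq:length}
d=R+\big(\tfrac12+o(1)\big)K,\qquad K=o(S).
\end{equation}
Suppose further that we are given variations of the endpoints such that
\begin{equation}\label{eq:admissible}
|\delta d|\le Cd,\quad|\delta A|\le CA,\quad|\delta a_k|\le C|a_k|,\qquad |\delta d|+|\delta\zeta|+|\delta a_k|\to0
\end{equation}
for all $k<m$. Then
\begin{equation}\label{eq:firstvar}
\delta d-[\eta\cdot\delta y]=\Big(\frac{\delta S}{2S}+o(1)\Big)K .
\end{equation}
\end{prop}

\begin{proof}
We shall repeatedly use that, by Lemma~\ref{lem:run},
\begin{equation}\label{eq:small}
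h^2=o(RK),\qquad h=o(U),\qquad K=o(R).
\end{equation}

\noindent\emph{Step 1: comparison with a boundary geodesic.}
The curve $y$ has $g_0$-length at most $2R$, so $v=d/R\le2$. Let $z^0=(y^0,\eta^0)$ be the orbit of $X_0$ which covers the minimizing geodesic from $y_0$ to $y_1$ in time $R$. Its speed is $v$. For small $R_0$ both $y$ and $y^0$ lie in one chart of a fixed finite atlas. We use the associated canonical coordinates and write $w=z-z^0=(w_y,w_\eta)$ and $W=\max|w|$.

We have $|w'|\le C(W+h)$ and $w_y(0)=w_y(R)=0$. Hence $|w_y|$ and $|w_\eta-w_\eta(0)|$ are at most $CR(W+h)$. Integrating the identity $w_y'=g_0^{-1}(y)w_\eta+O(|w_y|+h)$ over $[0,R]$, and using that $\int_0^Rg_0^{-1}(y)\de t\ge cR\,\mathrm{Id}$, we get $|w_\eta(0)|\le C(RW+h)$. For small $R_0$ we conclude that
\begin{equation}\label{eq:w}
|w|+|w'|\le Ch,\qquad w'=DX_0(z^0)\,w+x\,X_{\kappa_0}(z^0)+O(h^2).
\end{equation}

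\noindent\emph{Step 2: length.}
The action $\mathcal A(z)=\int_0^R\big(\eta\cdot y'-H(0,z)\big)\de t$ is stationary at $z^0$ among curves with the same endpoints $y_0,y_1$. By~\eqref{eq:w},
\[
\mathcal A(z)=\mathcal A(z^0)+O(Rh^2)=\tfrac12Rv^2+O(Rh^2).
\]
On the other hand $\eta\cdot y'=2H(x,z)=1-\theta^2$, and $H(0,z)=\frac12(1-\theta^2)-ux+O(h^2)$. By~\eqref{eq:virial},
\[
\mathcal A(z)=\tfrac12R-\tfrac12K+K+O(Rh^2).
\]
Hence $v^2=1+K/R+O(h^2)$. By~\eqref{eq:small},
\begin{equation}\label{eq:speed}
v=1+\big(\tfrac12+o(1)\big)\frac KR ,
\end{equation}
which is the first claim in~\eqref{eq:length}. In particular $d>0$ and $v\to1$.

\medskip\noindent\emph{Step 3: the curvature profile.}
Let $\Phi$ be the flow of $X_0$, and set $P(\tau)=\kappa_0(\Phi_{\tau d}\zeta)$ for $\tau\in[0,1]$. By homogeneity and~\eqref{eq:w},
\begin{equation}\label{eq:profile}
\kappa_0(z^0(t))=v^2P(t/R),\qquad u(t)=v^2P(t/R)+O(h).
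\end{equation}
By~\eqref{eq:noether}, the function $P$ solves the linear equation
\[
P^{(m)}=\sum_{k<m}d^{m-k}\,b_k(\Phi_{\tau d}\zeta)\,P^{(k)},\qquad P^{(k)}(0)=\kappa_k(\zeta)d^k .
\]
Let $Y_k$ be the solution of this equation whose Taylor polynomial of degree $m-1$ at $0$ is $\tau^k/k!$. It depends smoothly on $(\tau,\zeta,d)$, up to $d=0$. Hence
\begin{equation}\label{eq:Y}
|Y_k(\tau)|\le C\tau^k,\qquad|\delta Y_k(\tau)|\le C\tau^m\big(|\delta\zeta|+|\delta d|\big).
\end{equation}
Since $P=\sum_k\kappa_k(\zeta)d^kY_k$, we have $|P|\le CA$. Thus $U\le CA+Ch$, and $U\le CA$ by~\eqref{eq:small}. So $A>0$, and $K\le CS/\nu^2$ by~\eqref{eq:runest}. This completes the proof of~\eqref{eq:length}.

By homogeneity and~\eqref{eq:w} we also have $v^{k+2}\kappa_k(\zeta)=\kappa_k(z(0))+O(h)$. Together with~\eqref{eq:run}, this gives
\begin{equation}\label{eq:envelope}
A\sum_{k<m}|a_k|\,(t/R)^k\le C\big(Q_0(t)+h\big)\le C\big(u(t)+h\big).
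\end{equation}
Taking $t=R$ we see that $A\le CU$.

Now assume~\eqref{eq:admissible}, and set $\alpha=\delta A/A$ and $\beta=\delta d/d$. Both are bounded. Differentiating $P=A\sum_ka_kY_k$, we obtain
\[
\delta P=\alpha P+\Psi,\qquad\Psi=A\sum_{k<m}\big(\delta a_k\,Y_k+a_k\,\delta Y_k\big).
\]
By~\eqref{eq:admissible}, \eqref{eq:Y} and~\eqref{eq:envelope}, the remainder satisfies the two bounds
\[
|\Psi(t/R)|\le C\big(u(t)+h\big),\qquad\max|\Psi|=o(U).
\]
Fix $\sigma\in(0,1)$. On $[0,\sigma R]$ we use the first bound and the estimate $ux\le CK/R$. On $[\sigma R,R]$ we use the second bound and the inequality $u\ge c\sigma^mU$. We get
\[
\int_0^Rx\,|\Psi(t/R)|\de t\le C\sigma K+CRh^2+o(K),
\]
with $C$ independent of $\sigma$. As $\sigma$ is arbitrary,
\begin{equation}\label{eq:psi}
\int_0^Rx\,|\Psi(t/R)|\de t=o(K).
\end{equation}

\noindent\emph{Step 4: first variation.}
Let $Z=(Z_y,Z_\eta)$ be the variation of $z^0$ obtained by moving its endpoints while the time $R$ is kept fixed. Then $\delta v=\beta v$, so $|Z|\le C(|\delta\zeta|+|\beta|)\le C$. Also $Z'=DX_0(z^0)Z$. The linearized flow is symplectic, so~\eqref{eq:w} and~\eqref{eq:profile} give
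\begin{align*}
\big(w_\eta\cdot Z_y-w_y\cdot Z_\eta\big)'&=-x\,\mathrm d\kappa_0(z^0)Z+O(h^2)\\
&=-x\,v^2\big((2\beta+\alpha)P+\Psi\big)(t/R)+O(h^2).
\end{align*}
We integrate over $[0,R]$. At the endpoints $w_y=0$ and $Z_y=\delta y$. The first variation of the distance gives $[\eta^0\cdot\delta y]=v\,\delta d$. Moreover $\int_0^Rx\,v^2P(t/R)\de t=K+O(Rh^2)$ by~\eqref{eq:profile}. Using~\eqref{eq:small} and~\eqref{eq:psi}, we find
\[
[\eta\cdot\delta y]-v\,\delta d=-(2\beta+\alpha)K+o(K).
\]
By~\eqref{eq:speed} we have $(1-v)\,\delta d=-\frac12\beta K+o(K)$. Therefore
\[
\delta d-[\eta\cdot\delta y]=\big(\alpha+\tfrac32\beta\big)K+o(K).
\]
This is~\eqref{eq:firstvar}, because $\delta S/S=2\alpha+3\beta$.
\end{proof}

\section{Accumulation and well-ordering}\label{sec:main}

We can now prove Theorem~\ref{thm:B}.

\begin{theorem}\label{thm:dichotomy}
Let $\gamma_j$ be closed rays with $N_j$ reflections and lengths $L_j\to L\in[0,\infty)$.
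\begin{itemize}
\item[(i)] If $N_j$ is bounded, then $L_j=L$ for all large $j$.
\item[(ii)] If $N_j\to\infty$, then $L_j<L$ for all large $j$.
\end{itemize}
\end{theorem}

\begin{proof}
It suffices to show that every subsequence has a further subsequence satisfying the conclusion. So we may pass to subsequences freely.

\medskip\noindent\emph{Step 1: reduction to finite dimension.}
Split $\gamma_j$ as in Proposition~\ref{prop:decomp}. We may assume that the number of pieces, their types and the orientations of the runs do not depend on $j$. We may also assume that the number of chords of each run is either constant or divergent. In the first case we subdivide the run into its chords, which are geodesics of $\widetilde M$. We label the remaining runs by $i=1,\dots,r$. By Lemma~\ref{lem:run}, we have $r=0$ in case (i) and $r\ge1$ in case (ii). Set
\[
\mathcal K=K_1+\dots+K_r .
\]
Then $\mathcal K=0$ in case (i), while $\mathcal K>0$ and $\mathcal K\to0$ in case (ii). We are going to prove that, along a subsequence,
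\begin{equation}\label{eq:main}
c\,\mathcal K\le L-L_j\le C\mathcal K,
\end{equation}
which implies both assertions.

Call \emph{nodes} the endpoints of the pieces. We may assume that each node converges, and that it lies either on $\partial M$ for all $j$ or in the interior for all $j$. We let a node of the first kind vary in a small open box of an analytic chart of $\partial M$ around its limit. We let a node of the second kind vary in such a box in $\widetilde M$.

For a configuration $q$ of nodes, let $F(q)$ be the sum, over the pieces, of the distance between their two nodes. The distance is taken in $\widetilde M$ for geodesics of $\widetilde M$, and in $\partial M$ for geodesics of $\partial M$ and for runs. The two nodes of the $i$-th run also determine functions $d_i,\zeta_i,A_i,S_i,a_{ik}$ of $q$, by~\eqref{eq:data}. Let $X$ be the set of configurations at which all the distances in $F$ and all the $A_i$ are positive. If the boxes are small, the relevant inverse exponential maps are analytic on a neighborhood of their closures. Hence $X$ is open and definable, and all the above functions are definable and analytic on $X$.

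Let $q_j$ be the configuration of the nodes of $\gamma_j$, and let $f=F-L$. By Proposition~\ref{prop:variation}, $q_j\in X$ for large $j$, and at $q_j$
\begin{equation}\label{eq:excess}
f=L_j-L+\tfrac12\mathcal K+o(\mathcal K).
\end{equation}
In particular $f(q_j)\to0$. When $r=0$, all the terms $o(\mathcal K)$ in this proof are exactly zero.

\medskip\noindent\emph{Step 2: choice of the variation.}
We may assume that $d_i,A_i,a_{ik}$ and the coordinates of $\zeta_i$ converge along $q_j$, and that $|f|/S_i$ has a limit in $[0,\infty]$. Let $\mathcal I$ be the set of indices for which this limit is zero. We apply Lemma~\ref{lem:loja} to the following functions:
\begin{itemize}
\item the excess $f$;
\item the quotients $f/S_i$, for $i\in\mathcal I$;
\item the differences $\varphi-\lim_j\varphi(q_j)$, where $\varphi$ is one of $d_i,A_i,a_{ik}$ or a coordinate of $\zeta_i$.
\end{itemize}
Let $\delta$ be the derivative at $q_j$ along the resulting vector. For each $\varphi$ as above we have $|\delta\varphi|\le C|\varphi-\lim\varphi|$. This tends to zero, and it is at most $C|\varphi|$ for large $j$, whether or not the limit vanishes. Thus~\eqref{eq:admissible} holds for every run, and $\delta S_i/S_i$ is bounded. Moreover $\delta f=\lambda f$ with $1\le\lambda\le C$, and
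\begin{equation}\label{eq:gap}
\frac{\delta S_i}{S_i}\le\lambda-1\qquad\text{if }i\in\mathcal I\text{ and }f(q_j)\ne0 .
\end{equation}

\noindent\emph{Step 3: stationarity.}
Pair the momentum of $\gamma_j$ with the variation of the nodes. For each piece take the value at the final node minus the value at the initial node. These differences add up to zero, because the velocity is continuous at interior nodes, while at boundary nodes $\eta$ is continuous and the variation is tangent to $\partial M$. For a geodesic piece the difference equals the variation of the corresponding distance. For a run it is $[\eta\cdot\delta y]$. Hence~\eqref{eq:firstvar} gives
\begin{equation}\label{eq:balance}
\lambda f=\delta F=\sum_{i=1}^r\big(\delta d_i-[\eta\cdot\delta y]_i\big)=\frac12\sum_{i=1}^r\frac{\delta S_i}{S_i}K_i+o(\mathcal K).
\end{equation}
So $|f|\le C\mathcal K$, and~\eqref{eq:excess} yields $|L-L_j|\le C\mathcal K$. This proves~\eqref{eq:main} if $r=0$, and its upper bound in general.

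Let $r\ge1$. We may assume that either $f(q_j)\le0$ for all $j$, or $f(q_j)>0$ for all $j$. In the first case~\eqref{eq:excess} gives $L-L_j\ge\frac13\mathcal K$ for large $j$. Consider the second case. For $i\notin\mathcal I$ we have $S_i\le Cf\le C\mathcal K$, so $K_i=o(S_i)=o(\mathcal K)$. Using~\eqref{eq:gap} for the other indices, we deduce from~\eqref{eq:balance} that
\[
\lambda f\le\tfrac12(\lambda-1)\mathcal K+o(\mathcal K).
\]
By~\eqref{eq:excess} we conclude that
\[
L-L_j=\tfrac12\mathcal K-f+o(\mathcal K)\ge\Big(\frac1{2\lambda}-o(1)\Big)\mathcal K .
\]
Since $\lambda\le C$, this is the lower bound in~\eqref{eq:main}.
\end{proof}

Recall that the derived set of a subset of $\R$ is the set of its accumulation points. The next statement contains Theorem~\ref{thm:A}.

\begin{theorem}\label{thm:order}
The following hold.
\begin{itemize}
\item[(a)] For every $T\ge0$ there are $\eps>0$ and $N$ such that every closed ray with length in $[T,T+\eps]$ has length $T$ and at most $N$ reflections.
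\item[(b)] The set $\LL(M)$ is closed in $\R$ and well-ordered.
\item[(c)] There is $C$, depending only on $M$, such that the $k$-th derived set of $\LL(M)\cap[0,T]$ is empty for all integers $k\ge C(1+T)$. The order type of $\LL(M)$ is at most $\omega^\omega$.
\end{itemize}
\end{theorem}

\begin{proof}
If (a) fails, there are closed rays with $L_j\ge T$ and $L_j\to T$, such that for each $j$ either $L_j>T$ or $N_j\ge j$. By Theorem~\ref{thm:dichotomy}(ii) the sequence $N_j$ is bounded, and then Theorem~\ref{thm:dichotomy}(i) gives a contradiction. By (a), the set $\LL(M)$ contains no infinite strictly decreasing sequence, so it is well-ordered. Also, it does not accumulate at $0$.

Let $C_1$ be a large constant. Call a set $G$ of reflections of a closed ray a \emph{group} if $\theta(t)\,\#G\le C_1$ for all $t\in G$. By Lemma~\ref{lem:run}, we can fix $C_1$, depending only on $M$, so that the reflections of a run form a group, and so does any single reflection. Fix $T$, and let $\LL_k$ be the set of lengths at most $T$ of closed rays whose reflections are covered by at most $k$ groups. Set $\LL_{-1}=\emptyset$. By Proposition~\ref{prop:decomp}, we have $\LL(M)\cap[0,T]=\LL_k$ for some $k\le C(1+T)$.

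We claim that the derived set of $\LL_k$ is contained in $\LL_{k-1}$. Let $L_j\in\LL_k$ converge to $L$, with $L_j\ne L$, and let $\gamma_j$ be corresponding rays. Then $L>0$, and $N_j\to\infty$ by Theorem~\ref{thm:dichotomy}(i). In particular $k\ge1$. Pass to a subsequence such that $\gamma_j\to\gamma$ as in Lemma~\ref{lem:compact}, and such that each group has either divergent cardinality, or constant cardinality and convergent elements. At least one group is of the first kind, and on such groups $\theta_j\to0$ uniformly. By Lemma~\ref{lem:compact}, each reflection of $\gamma$ is then a limit of elements of a group of the second kind. The reflections of $\gamma$ arising from one such group form a group, because $\theta_j\to\theta$ and the cardinality cannot increase. Hence $L\in\LL_{k-1}$, as claimed.

The claim shows that $\LL(M)$ is closed, and it proves the first part of (c). A compact well-ordered subset of $\R$ is homeomorphic to its ordinal. If its $k$-th derived set is empty, this ordinal is less than $\omega^k$. Since this applies to $\LL(M)\cap[0,T]$ for every $T$, the order type of $\LL(M)$ is at most $\omega^\omega$.
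\end{proof}

When the boundary is strictly convex we can say more, still with no nondegeneracy assumption on its closed geodesics.

\begin{cor}\label{cor:convex}
Assume that $\kappa_0>0$ on unit covectors. Then every accumulation point of $\LL(M)$ is the length of a closed geodesic of $\partial M$, possibly iterated, and it is approached only from below. The order type of $\LL(M)$ is at most $\omega^2$.
\end{cor}

\begin{proof}
In the previous proof, the limit ray $\gamma$ has a contact time with $\theta=0$, coming from a group of divergent cardinality. Near any such time $u\ge c>0$, so $|E'|\le CE$ by~\eqref{eq:motion}, and $E$ vanishes identically. Hence the set $\{x=\theta=0\}$ is open and closed, and $\gamma$ is a closed geodesic of $\partial M$. These rays have no reflections. By Theorem~\ref{thm:dichotomy}(i), their lengths have no accumulation point. So the second derived set of $\LL(M)$ is empty, and the statement follows from Theorem~\ref{thm:order}(b).
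\end{proof}

\section{Examples}\label{sec:examples}

\textbf{Well-ordering cannot be improved to discreteness.} In the unit disc the closed rays are the iterates of the boundary and the inscribed regular polygons, possibly starred or iterated. Their lengths are $2\pi p$ and $2q\sin(\pi p/q)$, where $p\ge1$ and $q\ge2p$ are integers. For fixed $p$ the latter increase to $2\pi p$ as $q\to\infty$. So the order type is $\omega^2$, and the bound in Corollary~\ref{cor:convex} is attained. We do not know whether some nonconvex domain attains the bound $\omega^\omega$ of Theorem~\ref{thm:order}.

\medskip
\noindent\textbf{Analyticity cannot be replaced by smoothness.} We recall a standard construction. Let $\varphi\ge0$ be a smooth function on $[0,1]$ whose zero set is a Cantor set, and let $\psi(s)=1+\int_0^s\varphi$. Take a smooth bounded plane domain that contains the region $\{(s,t):0\le s\le1,\ 0<t<\psi(s)\}$, and whose boundary contains the lower and upper sides of this region. The vertical segment over a zero $s$ of $\varphi$ is orthogonal to the boundary at both ends. It therefore gives a closed ray of length $2\psi(s)$. As $\psi$ is strictly increasing, these lengths form a Cantor set, which is not well-ordered.

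\appendix

\section{Two facts on subsets of the line}\label{app:tools}

Both statements are classical. The second is usually attributed to Gallai.

\begin{lemma}\label{lem:line}
\begin{itemize}
\item[(a)] A finite subset of $\R$ with at least $2\cdot4^k$ elements contains points $a,t_0,\dots,t_k$ such that $0<|t_{i+1}-a|\le\frac12|t_i-a|$ for $0\le i<k$.
\item[(b)] Consider a family of compact intervals, all contained in a bounded set, of which at most $N$ are pairwise disjoint. Then there are $N$ points such that every interval of the family contains one of them.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Divide the convex hull of the set into four equal closed intervals, keep the points in a most populated one, and repeat. We obtain nested sets $G_0\supset\dots\supset G_k$, each with at least two elements, whose diameters satisfy $\Delta_{i+1}\le\Delta_i/4$. Take $a\in G_k$, and choose $t_i\in G_i$ with $\Delta_i/2\le|t_i-a|\le\Delta_i$.

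(b) For a finite family, select an interval with the least right endpoint, discard all the intervals containing that endpoint, and repeat. The selected intervals are pairwise disjoint, so the procedure stops after at most $N$ steps. For an infinite family, fix a compact interval $J$ containing all its members. The $N$-tuples in $J^N$ that meet a given member form a compact set. These sets have the finite intersection property, so they have a common element.
\end{proof}

\section{Rays with endpoints and networks}\label{app:nets}

Fix a finite graph, and pin some of its vertices at given points of $M$. A \emph{billiard network} maps each edge to a ray of positive length, continuously at the vertices and in accordance with the pins. At each vertex that is not pinned we require a balancing condition. If the vertex is mapped to the interior, the outgoing unit velocities add up to zero. If it is mapped to $\partial M$, the outgoing tangential covectors $\eta$ add up to zero.

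The proof of Theorem~\ref{thm:dichotomy} applies to a sequence of such networks, with $L_j$ the total length and $N_j$ the total number of reflections. Indeed, we split each edge by Proposition~\ref{prop:decomp}, we count the vertices among the nodes, and we keep the pinned nodes fixed in the definition of $X$ and $F$. The fact that the rays were closed entered only through the cancellation of the boundary terms in Step~3. For networks this cancellation follows from the balancing condition and from the vanishing of the variation at the pins.

Consequently the total lengths of the billiard networks with a given graph and given pins form a well-ordered set. In particular this holds for the lengths of the rays joining two given points of $M$.

\end{document}
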